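\documentclass{amsart}
\usepackage{amssymb}
\newtheorem{Thm}{Theorem}
\newtheorem{Cor}[Thm]{Corollary}
\newtheorem{Lem}{Lemma}
\DeclareMathOperator{\wt}{wt}

\begin{document}

\title[Counting thin subgraphs and complex conjugation]
{Counting thin subgraphs via packings:\\ vanishing exponents and the cost of complex conjugation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Bj\"orklund, Kaski, and Kowalik (SODA 2014) counted paths, matchings, and set
packings on $k$ out of $n$ elements below the meet-in-the-middle bound
$n^{k/2}$. With the permanent in view, they asked for a saving that persists
when $k$ grows with $n$. Today the best available exponent for fixed $k$ is
$O(k/\sqrt{\log k})$, and all known algorithms for the permanent take
exponential time.

We prove that at least one of two statements is true. Either some complex
tensor is asymptotically inequivalent, in Strassen's sense, to its own complex
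conjugate, or every pattern with $k$ edges can be counted in time
$n^{O(\sqrt k)}$, and permanents, numbers of Hamiltonian cycles, and numbers of
partitions into small sets can be computed in time $O(2^{\epsilon n})$ for every
$\epsilon>0$. We do not decide which statement holds. The proof rests on an
unconditional algorithm with exponent $O(\sqrt t)$ for the Kronecker powers of a
$t$-linear form whose flattenings all have full rank.

We also show, without any hypothesis, that $k$-vertex paths, matchings, and
other thin patterns can be counted in time $\binom nk^{o(1)}$ whenever
$k\to\infty$ and $k=o(n)$.
\end{abstract}

\maketitle

\section{Introduction}

How much of the work of exhaustive search is needed to count the copies of a
thin $k$-element pattern, such as a path, a matching, or a packing of sets,
among $n$ elements? Splitting the pattern in halves gives time
$\binom{n}{k/2}n^{O(1)}$ \cite{BHKK}. Bj\"orklund, Kaski, and Kowalik
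\cite{BKK} split it in thirds and reached $n^{0.455k+O(1)}$ for constant $k$.
They left open a corresponding improvement of the binomial bound, and noted that
it would speed up the permanent.

For constant $k$ the exponent has since fallen. Curticapean, Dell, and Marx
\cite{CDM} obtained $0.174k+o(k)$ for all patterns with $k$ edges, and Gaspers
\cite{Gas1} lowered this to $7k/48+o(k)$. The recent subexponential algorithms
for 3-SAT \cite{Ant,OAI}, in the general form due to Gaspers \cite{Gas2},
combine directly with \cite{CDM} to give $O(k/\sqrt{\log k})$. At the other end
of the range, Curticapean \cite{Cur} computed the permanent in time
$O^*((2-\epsilon)^n)$, followed by a better base \cite{Per} and by savings for
counting Hamiltonian cycles and perfect matchings \cite{Ham}.

Two questions remain. Can the exponent for constant $k$ be polynomially smaller
than $k$? Can one count in subexponential time when $k=n$? We show that a
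negative answer to either has an unexpected structural consequence: asymptotic
restriction of tensors can tell $i$ from $-i$.

\subsection{The Jastrow form}

We identify a tensor $T$ of order $t$ with the form
$T(F_1,\dots,F_t)=\sum_xT(x)\prod_uF_u(x_u)$. For even $t$ and distinct
\emph{nodes} $z=(z_1,\dots,z_t)$, let
\[
J_z(x)=\Bigl[\sum_ux_u=0\Bigr]\prod_{u<v}(z_u-z_v)^{2x_ux_v},
\qquad x\in\{\pm1\}^t,
\]
where $[\,\cdot\,]$ is Iverson's bracket. Such products are known in physics as
Jastrow wave functions. The Kronecker power $J_z^{\otimes d}$ has the same
formula, with $x_u\in\{\pm1\}^d$ and with $\langle x_u,x_v\rangle$ in place of
$x_ux_v$. Our main technical result evaluates it.

\begin{Thm}[Fast Jastrow forms]\label{thm:jastrow}
Over any field of characteristic zero, given distinct nodes $z$ and tables
$F_1,\dots,F_t$ on $\{\pm1\}^d$, one can compute
$J_z^{\otimes d}(F_1,\dots,F_t)$ with $2^{t+O(d\sqrt t)}$ arithmetic
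operations. The implied constant is absolute.
\end{Thm}

\noindent\emph{Remark.}
For fixed $t$ and tables of size $N=2^d$ this is $N^{O(\sqrt t)}$. In contrast,
for generic $z$ every flattening of $J_z$ has full rank (\S\ref{sect:match}),
so any fixed split in halves has rank $N^{t/2}$.

\subsection{Counting thin subgraphs and packings}

A \emph{restriction} of $B$ is a form $B(L_1F_1,\dots,L_tF_t)$ with linear maps
$L_u$. Following Strassen \cite{Str}, write $A\lesssim B$ if $A^{\otimes d}$ is
a sum of $2^{o(d)}$ restrictions of $B^{\otimes d}$. For each even $t$ fix
$z\in\mathbb C^t$ whose $2t$ real and imaginary parts are algebraically
independent over $\mathbb Q$. The \emph{cost of conjugation} $c(t)$ is the
least positive integer $c$ with
\[
\overline{J_z}\lesssim J_z^{\otimes c}.
\]
We will see that $c(t)<t$. If $\overline T\lesssim T$ for all tensors $T$, then
$c(t)=1$. All algorithms below are deterministic, and logarithms are binary.

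\begin{Thm}[Counting at the cost of conjugation]\label{thm:main}
\leavevmode
\begin{enumerate}
\item There is an absolute constant $C$ such that the copies of any fixed
graph with $k$ edges and no isolated vertices can be counted in an $n$-vertex
graph in time $O\bigl(n^{C\,c(2k)\sqrt k}\bigr)$.
\item Suppose that $c(t)=o(\sqrt t/\log t)$. Then for every $\epsilon>0$ there
is a $\delta>0$ such that time $O(2^{\epsilon n})$ suffices to
\begin{enumerate}
\item count the copies of a given graph of bounded treewidth, such as a
Hamiltonian cycle or a perfect matching, in an $n$-vertex graph;
\item count the tuples of a given length of pairwise disjoint sets from a
family of $s$-subsets of an $n$-set, for any $1\le s\le\delta n$;
\item compute the permanent of an $n\times n$ integer matrix with entries of
polynomial bit-length.
\end{enumerate}
\end{enumerate}
\end{Thm}

The same reductions give an unconditional result when the pattern occupies a
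small part of the universe. Put
\[
\Lambda=k\log(2n/k),
\]
so that $\Lambda=\Theta\bigl(\log\binom nk\bigr)$ for $k\le n/2$. In the next
theorem no parameter is assumed constant, and the implied constants are
absolute.

\begin{Thm}[Vanishing exponent]\label{thm:uncond}
Let $1\le k\le n$.
\begin{enumerate}
\item Given a $k$-vertex graph with a tree decomposition of width $p$, its
copies in an $n$-vertex graph can be counted in time
$2^{O(\Lambda/\sqrt{\log(2+\rho)})}n^{p+O(1)}$, where
$\rho=\min\{n/k,\ \Lambda/((p+1)\log 2n)\}$.
\item If $k=st$, the $t$-tuples of pairwise disjoint sets from a family of
$s$-subsets of an $n$-set can be counted in time
$2^{O(\Lambda/\sqrt{\log(2+\rho)})}n^{O(1)}$, where $\rho=\min\{n/k,\ t\}$.
\end{enumerate}
\end{Thm}

\noindent\emph{Remark.}
Let $k\to\infty$ and $k=o(n)$. The time is then $\binom nk^{o(1)}$ for all
patterns with $p=o(k/\log k)$, which include trees and planar graphs, and for
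all packings with $t\to\infty$. For paths and matchings on $k=\gamma n$
vertices, with $\gamma\le1/2$ fixed, it is
$2^{O(\gamma\sqrt{\log(1/\gamma)}\,n)}$. Counting in halves takes
$2^{\Theta(\gamma\log(1/\gamma)\,n)}$.

\subsection{On the hardness of counting in many parts}

A \emph{spectral point} is a normalized nonnegative function on tensors of a
given order that is additive under direct sums, multiplicative under Kronecker
products, and monotone under restriction. By Strassen's duality theorem
\cite{Str}, $A\lesssim B$ holds if and only if $\phi(A)\le\phi(B)$ for all
spectral points $\phi$. Theorem~\ref{thm:main} thus yields the following.

\begin{Cor}\label{cor}
At least one of these statements holds.
\begin{enumerate}
\item There are a spectral point $\phi$ over $\mathbb C$ and a tensor $T$ with
$\phi(\overline T)\ne\phi(T)$.
\item Patterns with $k$ edges can be counted in time $n^{O(\sqrt k)}$, and all
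conclusions of Theorem~\ref{thm:main}(2) hold.
\end{enumerate}
\end{Cor}

Flattening ranks and the quantum functionals \cite{CVZ} are invariant under
conjugation, and we know of no spectral point that has been shown not to be. A
proof that the permanent needs time $2^{\Omega(n)}$, or that counting
$k$-matchings needs exponent $\omega(\sqrt k)$, would show that such a point
exists.

\subsection{Overview of techniques and discussion}

To prove Theorem~\ref{thm:jastrow}, we keep the tables read so far merged at one
node, regard that node as a variable, and expand in partial fractions. Each pole
selects the next table to read. What must be remembered is described by $d$
integers and $d$ integer partitions of total size at most $dt$, and there are
only $2^{O(d\sqrt t)}$ such descriptions. The expansion is the operator product
expansion of lattice vertex operators \cite{Kac}. In a fixed order, these
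operators give the infinite matrix product representation of Jastrow states
\cite{MR,CS}. We get an exact and small representation because the order varies
from term to term. That varying the splits can defeat full rank was shown by Raz
and Yehudayoff \cite{RY}; here it must work for all Kronecker powers.

When nodes collide in pairs, $J_z$ degenerates to a perfect matching of wires.
Counting problems need several different matchings at once, which calls for
different nodes in different Kronecker factors. Theorem~\ref{thm:jastrow}
requires equal nodes. Conjugation bridges this gap: $\bar z$ is algebraically
independent of $z$, so a way to produce $J_{\bar z}$ from $J_z$ is a way to
produce every $J_w$.

The form of Corollary~\ref{cor} follows the results of Bj\"orklund and Kaski
\cite{BK}, Pratt \cite{Pra}, and Bj\"orklund \emph{et al.} \cite{BKKN}, who
derive smaller exponential bases from the asymptotic rank conjecture. Our
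reduction for disjointness splits the universe into blocks, as in \cite{BKKN},
and names sparse sets with few bits, as in \cite{ALSX}. Tensors indexed by
points on the sphere also occur in recent work on the asymptotic spectrum; see
\cite{ATG}.

We stress what is not proved. Our only bound on the cost of conjugation is
$c(t)<t$, so Theorem~\ref{thm:main} does not yet give a faster algorithm. The
first alternative of Corollary~\ref{cor} is quite conceivable, since Jastrow
states model chiral phases of matter. Theorem~\ref{thm:uncond} takes its speedup
from \cite{Gas2}. Its new content is the binomial bound for growing $k$, and it
gives nothing at $k=n$. It also uses many parts, so it answers the question of
\cite{BKK} for sparse patterns and not for their three-part form.

\subsection{Organization}

We prove Theorem~\ref{thm:jastrow} in \S\ref{sect:jastrow} and apply it to
networks in \S\ref{sect:networks}. In \S\ref{sect:tuples} we express
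disjointness by networks. Theorems~\ref{thm:main} and~\ref{thm:uncond} are
proved in \S\ref{sect:subgraphs} and \S\ref{sect:packings}.

\section{The partial fraction recurrence}\label{sect:jastrow}

\subsection{The states}

Take indeterminates $y_{ij}$ for $i\in[d]$ and $j\ge1$, and give $y_{ij}$ weight
$j$. A \emph{state} is a pair $(Q,\mu)$, where $Q\in\mathbb Z^d$ and $\mu$ is a
monomial in the $y_{ij}$. Its \emph{energy} is
\[
h(Q,\mu)=\langle Q,Q\rangle+\wt\mu .
\]
Only the state $(0,1)$ has energy zero.

\begin{Lem}\label{lem:count}
At most $e^{4d\sqrt t}$ states have energy at most $dt$.
\end{Lem}

\begin{proof}
For every $\beta>0$ their number is at most
\[
e^{\beta dt}\sum_{Q,\mu}e^{-\beta h(Q,\mu)}
=e^{\beta dt}\Bigl(\sum_{m\in\mathbb Z}e^{-\beta m^2}\Bigr)^d
\Bigl(\prod_{j\ge1}\frac1{1-e^{-\beta j}}\Bigr)^d .
\]
The sum over $m$ is at most $1+2/(e^\beta-1)\le e^{2/\beta}$. The natural
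logarithm of the product is
$\sum_{l\ge1}1/(l(e^{\beta l}-1))\le\pi^2/(6\beta)\le2/\beta$. Take
$\beta=2/\sqrt t$.
\end{proof}

Let $R\subseteq[t]$ index the tables not yet read, and let $x=(x_v)_{v\in R}$
with $x_v\in\{\pm1\}^d$. For a variable $\zeta$ put
$p^R_{ij}(\zeta)=\sum_{v\in R}x_{v,i}(\zeta-z_v)^{-j}$ and
\begin{multline*}
\Phi_{R,Q,\mu}(\zeta;x)=\Bigl[Q+\sum_{v\in R}x_v=0\Bigr]\,
\mu\bigl(p^R(\zeta)\bigr)\\
\times\prod_{v\in R}(\zeta-z_v)^{2\langle Q,x_v\rangle}
\prod_{\substack{v,v'\in R\\v<v'}}(z_v-z_{v'})^{2\langle x_v,x_{v'}\rangle}.
\end{multline*}
Here $\mu(p^R(\zeta))$ is obtained by substituting $p^R_{ij}(\zeta)$ for
$y_{ij}$. Note that $\Phi_{[t],0,1}(\zeta;x)=J_z^{\otimes d}(x)$.

\subsection{Expansion at a node}

For a state $(Q,\mu)$ and $a\in\{\pm1\}^d$, define a Laurent series in $\eta$
with coefficients in $\mathbb Q[y]$ by
\begin{equation}\label{eq:L}
L_{Q,\mu,a}=\eta^{2\langle Q,a\rangle}\,\mu(\tilde y)\,
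\exp\Bigl(2\sum_{i=1}^dQ_i\sum_{l\ge1}\frac{(-1)^{l-1}}{l}\eta^ly_{il}\Bigr),
\end{equation}
where
\[
\tilde y_{ij}=a_i\eta^{-j}+\sum_{l\ge0}\binom{-j}{l}\eta^ly_{i,j+l}.
\]
Write $L_{Q,\mu,a}[r,\nu]\in\mathbb Q$ for the coefficient of $\eta^{-r}\nu$,
where $r\in\mathbb Z$ and $\nu$ is a monomial.

\begin{Lem}\label{lem:expand}
Let $v\in R$, $R'=R\setminus\{v\}$, and $a=x_v$. Then
\[
\Phi_{R,Q,\mu}(z_v+\eta;x)=\sum_{r,\nu}L_{Q,\mu,a}[r,\nu]\,\eta^{-r}\,
\Phi_{R',Q+a,\nu}(z_v;x|_{R'}).
\]
Moreover, $L_{Q,\mu,a}[r,\nu]\ne0$ implies
\begin{equation}\label{eq:energy}
h(Q+a,\nu)=h(Q,\mu)+d-r.
\end{equation}
\end{Lem}

\begin{proof}
Substitute $y_{ij}=p^{R'}_{ij}(z_v)$. By the binomial series, $\tilde y_{ij}$
becomes $p^R_{ij}(z_v+\eta)$. By the logarithmic series, the exponential in
\eqref{eq:L} becomes
\[
\prod_{v'\in R'}\Bigl(1+\frac{\eta}{z_v-z_{v'}}\Bigr)^{2\langle Q,x_{v'}\rangle}.
\]
Hence at $\zeta=z_v+\eta$ we have
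\[
\mu(p^R(\zeta))\prod_{v'\in R}(\zeta-z_{v'})^{2\langle Q,x_{v'}\rangle}
=L_{Q,\mu,a}\prod_{v'\in R'}(z_v-z_{v'})^{2\langle Q,x_{v'}\rangle}.
\]
The pairs containing $v$ contribute
$\prod_{v'\in R'}(z_v-z_{v'})^{2\langle a,x_{v'}\rangle}$, with no sign because
the exponents are even. This replaces $Q$ by $Q+a$ in the last product. The
brackets on the two sides agree, so the identity follows.

Now give $\eta$ weight $-1$. Then $\tilde y_{ij}$ is homogeneous of weight $j$
and the exponential is homogeneous of weight zero. A nonzero coefficient
therefore has $\wt\nu+r=\wt\mu-2\langle Q,a\rangle$. Adding
$\langle Q+a,Q+a\rangle=\langle Q,Q\rangle+2\langle Q,a\rangle+d$ gives
\eqref{eq:energy}.
\end{proof}

\subsection{The recurrence}

For $u\notin R$ define
\[
W(u,R,Q,\mu)=\sum_x\Phi_{R,Q,\mu}(z_u;x)\prod_{v\in R}F_v(x_v).
\]
Suppose first that $h(Q,\mu)>0$. If the bracket in $\Phi$ is nonzero, then
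$\sum_v\langle Q,x_v\rangle=-\langle Q,Q\rangle$. So
$\Phi_{R,Q,\mu}(\zeta;x)$ is a rational function of $\zeta$ of degree at most
$-2\langle Q,Q\rangle-\wt\mu<0$, with poles only at the $z_v$, $v\in R$. It thus
equals the sum of its principal parts, and Lemma~\ref{lem:expand} gives
\begin{equation}\label{eq:rec}
W(u,R,Q,\mu)=\sum_{v\in R}\sum_aF_v(a)\sum_{r\ge1}\sum_\nu
\frac{L_{Q,\mu,a}[r,\nu]}{(z_u-z_v)^r}\,W(v,R\setminus\{v\},Q+a,\nu).
\end{equation}
For $R=\emptyset$ both sides vanish.

For the state of energy zero we have $W(u,\emptyset,0,1)=1$. If
$R\ne\emptyset$, then with $v=\min R$ the definition gives
\begin{equation}\label{eq:zero}
W(u,R,0,1)=\sum_aF_v(a)\,W(v,R\setminus\{v\},a,1).
\end{equation}
The right-hand side does not involve $u$. For $R=[t]$ it equals
$J_z^{\otimes d}(F_1,\dots,F_t)$.

\subsection{Running-time analysis}

Each use of \eqref{eq:rec} or \eqref{eq:zero} removes one element of $R$ and,
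by \eqref{eq:energy}, raises the energy by at most $d$. Thus only states of
energy at most $dt$ occur. By Lemma~\ref{lem:count} there are
$M\le e^{4d\sqrt t}$ of them. We tabulate at most $t2^tM$ values $W$. Each is a
sum of at most $t2^dM$ terms, since $r$ is determined by \eqref{eq:energy}.

For the same reason, the required coefficients of \eqref{eq:L} can be found by
setting $\eta=1$ and discarding monomials of weight above $dt$. For each
$(Q,\mu,a)$ this takes $(dt)^{O(1)}$ operations on polynomials with at most $M$
terms. The total is $2^{t+O(d\sqrt t)}$, which proves
Theorem~\ref{thm:jastrow}.

The coefficients have bit-length $(dt)^{O(1)}$, with a common denominator of
that length, and the recurrence has depth $t$. Hence, for fixed nodes in a fixed
number field and tables with a common denominator, all numbers have bit-length
polynomial in $d$ and in the bit-length of the table entries.

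\section{Evaluating networks}\label{sect:networks}

A \emph{network} is a loopless multigraph whose edges, the \emph{wires}, carry
one bit each. Every vertex has a table that assigns an integer to each setting
of its wires. The \emph{value} of the network is the sum, over all settings of
all wires, of the product of the selected entries. A \emph{$(b,w)$-network} has
at most $b$ vertices and maximum degree at most $w$, where $w\ge1$.

\subsection{The known bound}

Gaspers \cite[Theorem~27]{Gas2} proves the following. Consider a sum of products
of constraint functions over a commutative ring. Let the width of a constraint
be the logarithm of the size of its table. If the widths are at most $B$ and sum
to $L$, then $2^{O(L/\sqrt{\log(2+L/B)})}$ operations compute the sum. Since
$x/\sqrt{\log(2+x)}$ is increasing, this implies the next lemma, which we use
only for Theorem~\ref{thm:uncond}.

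\begin{Lem}[\cite{Gas2}]\label{lem:known}
The value of a $(b,w)$-network can be computed with
$2^{O(bw/\sqrt{\log(2+b)})}$ ring operations, table queries, and other steps.
\end{Lem}

We run this algorithm modulo a sufficiently large power of two.

\subsection{From the conjugate to every matching}\label{sect:match}

We first check that $c(t)<t$. Fix all but two signs in $J_z$ so that they sum to
zero. What remains is an invertible $2\times2$ matrix, that is, a wire. So $t-1$
copies of $J_z$ give a wire from the first mode to each other mode. This star
restricts to every tensor of format $2\times\dots\times2$.

For a perfect matching $\pi$ on $[t]$, let
$E_\pi(x)=\prod_{uv\in\pi}[x_u=-x_v]$. Choose distinct numbers $\xi_e$ for
$e\in\pi$, and put the two ends of $e$ at the nodes $\xi_e$ and $\xi_e+\eta$.
For these nodes $w(\eta)$ we have
\begin{equation}\label{eq:limit}
\lim_{\eta\to0}\eta^tJ_{w(\eta)}=E_\pi .
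\end{equation}
Indeed, $\eta^t$ and the matched pairs contribute
$\prod_{uv\in\pi}\eta^{2+2x_ux_v}$, which tends to $E_\pi(x)$. The remaining
factors have a finite limit, which is $1$ when all matched signs are opposite.

In particular, for $|S|\le t/2$ we may match $S$ into its complement. Then
\eqref{eq:limit} shows that the flattening of $J_z$ along $S$ has rank $2^{|S|}$
for generic $z$.

\begin{Lem}\label{lem:match}
Let $z$ be the nodes in the definition of $c=c(t)$. Then
$E_\pi\lesssim J_z^{\otimes c}$ for every perfect matching $\pi$.
\end{Lem}

\begin{proof}
We have $\overline{J_z}=J_{\bar z}$, so $J_{\bar z}^{\otimes d}$ is a sum of
$m(d)=2^{o(d)}$ restrictions of $J_z^{\otimes cd}$. The $2t$ coordinates of $z$
and $\bar z$ are algebraically independent over $\mathbb Q$.

Let $G$ be the set of $w\in\mathbb C^t$ whose coordinates are algebraically
independent over $\mathbb Q(z)$. For $w\in G$, the isomorphism
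$\mathbb Q(z,\bar z)\to\mathbb Q(z,w)$ that fixes $z$ and sends $\bar z$ to $w$
extends to a field automorphism of $\mathbb C$. Apply it to the entries of all
linear maps in the decomposition. It follows that $J_w^{\otimes d}$ is a sum of
the same number $m(d)$ of restrictions of $J_z^{\otimes cd}$.

Let $V$ be the linear span of $\{J_w^{\otimes d}:w\in G\}$. After multiplication
by $\prod_{u<v}(w_u-w_v)^{2d}$, the entries of $J_w^{\otimes d}$ are polynomials
of degree at most $4dt$ in each $w_u$. Hence $\dim V\le(4dt+1)^t$.

The complement of $G$ is a countable union of hypersurfaces, so $G$ is dense.
Since $V$ is closed, it contains $J_w^{\otimes d}$ for all distinct nodes $w$,
and by \eqref{eq:limit} it contains $E_\pi^{\otimes d}$. Choose a basis of $V$
from its spanning set. This writes $E_\pi^{\otimes d}$ as a sum of
$(4dt+1)^tm(d)=2^{o(d)}$ restrictions of $J_z^{\otimes cd}$.
\end{proof}

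\subsection{From matchings to networks}

\begin{Lem}\label{lem:net}
There is an absolute constant $C_0$ such that, for every fixed $b$, the value of
a $(b,w)$-network can be computed in time $O(2^{C_0c(2b)\sqrt b\,w})$ times a
polynomial in the bit-length of its entries.
\end{Lem}

\begin{proof}
We may assume that $w$ is an integer and, after adding isolated vertices with
table $1$, that there are exactly $b$ vertices. We first make the network
uniform. Orient the wires arbitrarily. By K\H{o}nig's edge-coloring theorem,
applied to the bipartite multigraph of tails and heads, we can color the wires
with $w$ colors so that each vertex has at most one outgoing and one incoming
wire of each color.

Add $b$ \emph{relay} vertices and give each at most $\lceil w/b\rceil$ colors.
Replace every wire by two wires through the relay of its color, and let the
relay test that their bits agree. An original vertex and a relay are now joined
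by at most $2\lceil w/b\rceil$ wires. For any $\lambda\ge2\lceil w/b\rceil$, we
can add wires that the relays force to zero, so that this number is exactly
$\lambda$. The value is unchanged.

Put $t=2b$ and $c=c(t)$, and split $K_{b,b}$ into perfect matchings
$\pi_1,\dots,\pi_b$. Encode bits as signs, with the opposite convention at the
relays. The value of the network is then the form
\begin{equation}\label{eq:uniform}
E_{\pi_1}^{\otimes\lambda}\otimes\dots\otimes E_{\pi_b}^{\otimes\lambda}
\end{equation}
evaluated at the tables.

By Lemma~\ref{lem:match} there is a $\lambda_0$, depending only on $b$, such
that each $E_{\pi_a}^{\otimes\lambda_0}$ is a sum of $2^{\lambda_0}$
restrictions of $J_z^{\otimes c\lambda_0}$. These $b$ identities form one finite
system of polynomial equations over $\mathbb Q$. Its unknowns are the nodes, the
inverses of their differences, and the entries of the linear maps. The system
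has a complex solution, so by the Nullstellensatz it has a solution in a number
field. We build that solution into the algorithm and call its nodes $z'$.

Let $\lambda$ be the least admissible multiple of $\lambda_0$, so that
$b\lambda\le2w+O_b(1)$. Taking Kronecker products of the identities writes
\eqref{eq:uniform} as a sum of $2^{b\lambda}$ restrictions of
$J_{z'}^{\otimes cb\lambda}$. For each term we apply the linear maps to the
tables, with $O_b(2^{O(cb\lambda)})$ operations, and invoke
Theorem~\ref{thm:jastrow} with $d=cb\lambda$. The total is
$O_b(2^{O(c\sqrt b\,w)})$ operations, on numbers of polynomial bit-length.
\end{proof}

\section{Weighted disjoint tuples}\label{sect:tuples}

For functions $f_u:\binom{[n]}{q_u}\to\mathbb Z$, let
\[
\Delta(f_1,\dots,f_\ell)=\sum_{A_1,\dots,A_\ell\text{ pairwise disjoint}}
\ \prod_uf_u(A_u).
\]
The form studied in \cite{BKK} has $\ell=3$. We assume that all values have
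bit-length polynomial in $n$.

\begin{Lem}\label{lem:reduce}
Let $\ell\le m$ and $1\le q_u\le q\le n$ for all $u$. Then
$\Delta(f_1,\dots,f_\ell)$ is the sum of the values of at most $(n+1)^{2m^2}$
explicit $(2m,w)$-networks, where $w=q\log(emn/q)+m$. Each table entry can be
computed in polynomial time with at most one query to some $f_u$.
\end{Lem}

\begin{proof}
A \emph{type} consists of integers $0=r_0<r_1<\dots<r_\ell\le n$, which define
blocks $U_v=\{r_{v-1}+1,\dots,r_v\}$, and integers $0\le k_{uv}\le|U_v|$ with
$\sum_vk_{uv}=q_u$ and $\sum_uk_{uv}=q_v$. The types can be listed by trying
$(n+1)^{2m^2}$ candidates.

The network of a type has $\ell$ left and $\ell$ right vertices. Left vertex $u$
and right vertex $v$ share $\lceil\log\binom{|U_v|}{k_{uv}}\rceil$ wires, which
give the lexicographic rank of a set $X_{uv}\in\binom{U_v}{k_{uv}}$. Tables
vanish on invalid ranks. The table at left vertex $u$ is
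$f_u(\bigcup_vX_{uv})$. The table at right vertex $v$ is $1$ if the sets
$X_{1v},\dots,X_{\ell v}$ are pairwise disjoint and cover $r_v$, and $0$
otherwise.

A setting accepted by all right vertices gives pairwise disjoint sets
$A_u=\bigcup_vX_{uv}$. Conversely, each disjoint tuple arises from exactly one
type and setting. Indeed, $r_v$ must be the $(q_1+\dots+q_v)$th smallest element
of $\bigcup_uA_u$, and then $X_{uv}=A_u\cap U_v$. So the values sum to $\Delta$.

Finally, $\prod_v\binom{|U_v|}{k_{uv}}\le\binom n{q_u}$ and
$\prod_u\binom{|U_v|}{k_{uv}}\le\binom{mn}{q_v}$. Both are at most $(emn/q)^q$,
and rounding adds at most $m$ wires at a vertex.
\end{proof}

\begin{Lem}\label{lem:tuples}
Let $m\ge2$, $\ell\le m$, and $q_u\ge1$ for all $u$. Counting a query to an
$f_u$ as one step, we can compute $\Delta(f_1,\dots,f_\ell)$ in time
\begin{enumerate}
\item $2^{O(n\,c(4m)\log m/\sqrt m)}n^{O_m(1)}$, if $m$ is fixed and all
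$q_u\le2n/m$;
\item $2^{O(\Lambda/\sqrt{\log m})}n^{O(1)}$, if $m^4\le k$, $m\le n/k$, and all
$q_u\le2k/m$.
\end{enumerate}
\end{Lem}

\begin{proof}
For (1), use Lemma~\ref{lem:reduce} with $q=2n/m$, so that
$w=O(n\log m/m)+m$. Then apply Lemma~\ref{lem:net} with $b=2m$.

For (2), take $q=2k/m$. Then
$2mw\le4k\log(e(n/k)^3)+2m^2=O(\Lambda)$, so Lemma~\ref{lem:known} evaluates each
network within the bound. Since
\begin{equation}\label{eq:logs}
\log2n\le\log(2k)\log(2n/k),
\end{equation}
the logarithm of the number of networks is at most
$2\Lambda\log(2k)/\sqrt k=O(\Lambda/m)$.
\end{proof}

\section{Counting thin subgraphs in many parts}\label{sect:subgraphs}

Throughout this section $P$ is the pattern and $H$ is the $n$-vertex host.

\subsection{Fixed patterns}

Let $P$ have $k$ edges and no isolated vertices. By M\"obius inversion over the
partitions of $V(P)$, the number of copies of $P$ is a fixed rational linear
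combination of the numbers of homomorphisms $P'\to H$, where $P'$ ranges over
the loopless quotients of $P$; see \cite{CDM}. Each $P'$ has at most $k$ edges
and no isolated vertices.

Form a network with one vertex for each edge of $P'$. For each $a\in V(P')$,
link the edges at $a$ in a path by bundles of $\lceil\log n\rceil$ wires that
name the image of $a$. The table of the edge $aa'$ counts the ordered pairs of
adjacent vertices of $H$ that agree with its at most four bundles. This is a
$(k,4\lceil\log n\rceil)$-network whose value is the number of homomorphisms.
Lemma~\ref{lem:net} now proves Theorem~\ref{thm:main}(1).

\subsection{Growing patterns}

Now let $P$ have $k\le n$ vertices and a tree decomposition of width $p$. We use
the approach of Fomin \emph{et al.} \cite{FLRRS}, with $m$ parts in place of
two.

\begin{Lem}\label{lem:sep}
For every $m\ge1$ we can find in polynomial time a set $S\subseteq V(P)$ with
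$|S|\le m(p+1)$ and a partition of $V(P)\setminus S$ into $\ell\le m$ nonempty
sets $V_1,\dots,V_\ell$ of size at most $2k/m$, with no edges between them.
\end{Lem}

\begin{proof}
Root the decomposition. While more than $k/m$ vertices remain, take a lowest
node whose subtree contains more than $k/m$ remaining vertices, add its bag to
$S$, and remove all vertices of the subtree. There are fewer than $m$ rounds.

Consider a component of $P-S$ in the first round that removes one of its
vertices. It avoids the chosen bag, so it lies in the subtree of one child and
has at most $k/m$ vertices. A component that is never touched also has at most
$k/m$ vertices. Collect the components into parts, closing a part once it has at
least $k/m$ vertices.
\end{proof}

For an injective homomorphism $\varphi:P[S]\to H$, let $f_u^\varphi(A)$ count
its extensions to injective homomorphisms from $P[S\cup V_u]$ that map $V_u$
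onto $A$. The number of injective homomorphisms $P\to H$ is
\begin{equation}\label{eq:inj}
\sum_\varphi\Delta(f_1^\varphi,\dots,f_\ell^\varphi),
\end{equation}
a sum of at most $n^{m(p+1)}$ terms. We have $f_u^\varphi(A)=0$ if $A$ meets
$\varphi(S)$. Otherwise
\begin{equation}\label{eq:ie}
f_u^\varphi(A)=\sum_{B\subseteq A}(-1)^{|A\setminus B|}N_u^\varphi(B),
\end{equation}
where $N_u^\varphi(B)$ counts the homomorphic extensions that map $V_u$ into
$B$. Dynamic programming on the decomposition \cite{DST} finds $N_u^\varphi(B)$
in time $n^{p+O(1)}$. So a query to $f_u^\varphi$ costs $2^{2k/m}n^{p+O(1)}$.
The number of copies of $P$ is \eqref{eq:inj} divided by the number of
automorphisms of $P$, which is \eqref{eq:inj} for $H=P$.

For Theorem~\ref{thm:main}(2a), the width $p$ is constant, and a decomposition
can be found in polynomial time. By hypothesis $c(4m)\log m/\sqrt m\to0$. Hence
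Lemma~\ref{lem:tuples}(1) with a large enough constant $m$ gives total time
$O(2^{\epsilon n})$.

For Theorem~\ref{thm:uncond}(1), suppose first that $\rho<16$. Take
$S=\emptyset$ and a single part, and sum \eqref{eq:ie} over all $k$-sets $A$.
This takes time $2^{O(\Lambda)}n^{p+O(1)}$. Otherwise let
$m=\lfloor\rho^{1/4}\rfloor$. Since $\rho\le\Lambda/\log2n\le k$,
Lemma~\ref{lem:tuples}(2) applies. Both $2k/m$ and
$m(p+1)\log n\le m\Lambda/\rho$ are $O(\Lambda/m)$, so we compute
\eqref{eq:inj} in the claimed time. Formula \eqref{eq:ie} with a single part
counts the automorphisms in time $2^kk^{p+O(1)}$. This also fits, because
$\rho\le n/k$ gives $k=O(\Lambda/\sqrt{\log(2+\rho)})$.

The remark after Theorem~\ref{thm:uncond} follows since
$\Lambda/\log2n\ge k/\log2k$ by \eqref{eq:logs}.

\section{Counting set packings and permanents in many parts}\label{sect:packings}

Let $\mathcal F\subseteq\binom{[n]}s$ and $k=st\le n$. Split the $t$ positions
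of a tuple into $\ell\le m$ nonempty groups of sizes $t_u\le\lceil t/m\rceil$.
For $|A|=st_u$ put
\[
f_u(A)=\sum_{B\subseteq A}(-1)^{|A\setminus B|}
\bigl|\{X\in\mathcal F:X\subseteq B\}\bigr|^{t_u}.
\]
By inclusion--exclusion, this counts the $t_u$-tuples from $\mathcal F$ with
union $A$. Their sets are disjoint because of the size of $A$. Hence the number
of packings is $\Delta(f_1,\dots,f_\ell)$. Once $\mathcal F$ is sorted, a query
costs $3^{|A|}n^{O(1)}$.

For Theorem~\ref{thm:uncond}(2), sorting fits within the bound, since
$\log|\mathcal F|\le s\log(en/s)=O(\Lambda\log(2t)/t)$. If $\rho<16$, use a
single group and sum over all $k$-sets $A$. Otherwise let
$m=\lfloor\rho^{1/4}\rfloor\le t$. Then $st_u\le2k/m$, and
Lemma~\ref{lem:tuples}(2) finishes the proof of Theorem~\ref{thm:uncond}.

For Theorem~\ref{thm:main}(2b), take a large constant $m$ and $\delta=1/m$. Then
$st_u\le k/m+s\le2n/m$ and $|\mathcal F|\le2^{O(n\log m/m)}$, so
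Lemma~\ref{lem:tuples}(1) gives time $O(2^{\epsilon n})$.

Finally, split the rows of an $n\times n$ matrix into $m$ nonempty groups of
size at most $2n/m$. Let $f_u(A)$ be the permanent of the square submatrix with
the rows of group $u$ and the columns $A$. By Laplace expansion, the permanent
is $\Delta(f_1,\dots,f_m)$. Ryser's formula answers a query in time
$2^{2n/m}n^{O(1)}$, so Lemma~\ref{lem:tuples}(1) gives (2c). This finishes the
proof of Theorem~\ref{thm:main}.

\end{document}
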